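\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{expl}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\db{\overline\partial_b}
\def\supp{\operatorname{supp}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\qed{\hfill$\Box$}

\begin{document}

\title{\bf On the Hartogs extension theorem for smooth CR manifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $M$ be a generic submanifold of a complex manifold. In the real-analytic category, Henkin and Michel characterized the local Hartogs phenomenon on $M$ by the absence of strictly pseudoconvex points, and Porten later treated smooth hypersurfaces. We solve the smooth problem in every codimension: CR functions and CR distributions extend across small compact sets if and only if $M$ is nowhere strictly pseudoconvex and has CR dimension at least two. We also prove the global Hartogs theorem on every closed weakly $2$-pseudoconcave generic submanifold of a Stein manifold, with no assumption of minimality or of constant Levi rank. The extensions are obtained as boundary values of ambient functions of polynomial growth.
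\end{abstract}

\section{Introduction}

Let $M$ be a $\mathcal C^\infty$-smooth generic submanifold of a complex manifold $X$, of CR dimension $m\ge1$ and codimension $d\ge1$, and let $HM=TM\cap JTM$. By Hartogs' theorem, holomorphic functions of two or more variables have no compact singularities. We study the same question for CR functions, the extension being sought within $M$.

The answer involves Levi forms. For a real function $\psi$ we write, in holomorphic coordinates,
\[
\ell_\psi(Y)=\operatorname{Hess}\psi(Y,Y)+\operatorname{Hess}\psi(JY,JY).
\]
The \emph{Levi forms of $M$ at $p$} are the restrictions to $H_pM$ of the forms $\ell_\rho$, where $\rho$ is smooth, real and zero on $M$ near $p$. We call $M$ \emph{weakly $q$-pseudoconcave} if all its Levi forms have at least $q$ nonpositive eigenvalues. For $q=1$ we say \emph{weakly pseudoconcave}; this means that $M$ has no strictly pseudoconvex point.

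Henkin \cite{He} proved the local Hartogs theorem when every nonzero conormal gives a Levi form with a strictly negative eigenvalue. Henkin and Michel \cite{HM} showed that, on a real-analytic $M$ of dimension at least three, real-analytic CR functions have the local extension property exactly when $M$ is weakly pseudoconcave. For smooth CR functions they treated quadrics and manifolds foliated by complex curves. Porten \cite{P} removed the analyticity assumptions for hypersurfaces, where he obtained extension of holomorphic germs and, for suitably shaped domains, of continuous CR functions. To our knowledge the smooth problem has remained open in higher codimension.

The global problem behaves differently: Hill and Nacinovich \cite{HN1} found a closed strictly pseudoconcave hypersurface on which extension fails, see also \cite{HP}. For closed submanifolds of Stein manifolds, extension was proved by Laurent-Thi\'ebaut \cite{LT} under strict $2$-pseudoconcavity, and by Brinkschulte \cite{Br} for weakly $2$-pseudoconcave hypersurfaces of constant signature. We also recall a theorem, due we believe to Brinkschulte, for weakly $2$-pseudoconcave manifolds which are minimal and have trivial normal bundle.

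A \emph{CR orbit} of an open set $U\subset M$ consists of all points that can be joined to a given one by piecewise smooth curves in $U$ tangent to $HM$. A compact set $K\subset U$ is \emph{non-confining} if no CR orbit of $U\setminus K$ is relatively compact in $U$. We consider four classes: CR distributions, continuous CR functions, smooth CR functions, and \emph{holomorphic germs}, that is, functions which are locally restrictions of holomorphic functions.

\begin{defi}
\emph{Hartogs extension} holds in $U$ for one of these classes if, for every non-confining compact set $K\subset U$ and every open $V$ with $K\subset V\subset U$, each member of the class on $V\setminus K$ extends to a member of the class on $V$.
\end{defi}

The condition on $K$ replaces connectedness of the complement, which is not enough. In $\C^2_\zeta\times\R_s$ take $K=S^3\times[-1,1]$ and $0\ne\chi\in\mathcal C_c^\infty(-1,1)$. The CR function equal to $\chi(s)$ for $|\zeta|<1$ and to $0$ elsewhere does not extend across $K$.

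\begin{thm}\label{main} {\bf (Main Theorem)}

{\bf a)} Let $p\in M$. Hartogs extension for CR distributions holds in arbitrarily small neighborhoods of $p$ if and only if $m\ge2$ and $M$ is weakly pseudoconcave near $p$. The same equivalence is true for continuous and for smooth CR functions, and the condition is sufficient for holomorphic germs.

{\bf b)} If $X$ is Stein and $M$ is closed in $X$ and weakly $2$-pseudoconcave, then Hartogs extension holds in $M$ for all four classes.
\end{thm}

Sufficiency will be derived from Theorem \ref{general}, which solves $\db$ with compact support and also covers a class of entire graphs. That theorem gives a version with data on a boundary as well.

\begin{cor}\label{bochner}
Let $U$ be as in Theorem \ref{general}, and let $\Omega\Subset U$ be smoothly bounded with $\overline\Omega$ non-confining. If $u\in\mathcal C^\infty(\overline\Omega)$ and $\db u$ vanishes to infinite order on $\partial\Omega$, then some CR function in $\mathcal C^\infty(\overline\Omega)$ agrees with $u$ to infinite order on $\partial\Omega$.
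\end{cor}

Part b) is false with $2$ replaced by $1$ (Example \ref{quadric}). Its hypothesis is exactly what is needed for the CR analogue of E.~E.~Levi's one-sided extension theorem.

\begin{thm}\label{levi}
$M$ is weakly $2$-pseudoconcave if and only if it has the following property. Let $p\in M$, let $\psi$ be smooth and strictly plurisubharmonic near $p$ with $\psi(p)=0$ and $d\psi|_{H_pM}\neq0$, and let $V$ be a small neighborhood of $p$ in $M$. Then every CR distribution on $V\cap\{\psi>0\}$ extends across $p$ as a CR distribution.
\end{thm}

Our method has parallels with the work of Boggess, Dwilewicz and Porten \cite{BDP} on unbounded domains in $\C^n$. They move the extension problem into the ambient space, solve $\overline\partial$ there, and use functions of polynomial growth, which have distributional boundary values, to pass between ambient geometry and CR distributions. We adapt their use of polynomial growth to treat distributions in higher codimension. Since $M$ no longer has sides, the time parameter of the Baouendi--Treves Gaussian \cite{BT} replaces the distance to the boundary. The maximum principle yields the polynomial growth. Applying Gaussians to closed forms goes back to Treves' approximate Poincar\'e lemma \cite{T}, and the ambient equation is solved as in Ehrenpreis' proof of Hartogs' theorem \cite{E}.

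Section 2 collects the tools. Section 3 constructs solutions of polynomial growth, and Section 4 deduces local extension. The obstructions are described in Section 5. The global theorem is proved in Section 6, and Section 7 treats one-sided extension.

\section{Preliminaries}

{\bf CR orbits.}
A subset of an open set $U\subset M$ is \emph{CR invariant} if it is a union of CR orbits of $U$. We use Treves' uniqueness theorem: \emph{the support of a CR distribution on $U$ is CR invariant}; see \cite[\S II.3]{T} or \cite[\S III.2]{BCH}.

{\bf Weak pseudoconcavity.}
In the next three lemmas, $M$ is a weakly pseudoconcave CR submanifold of $\C^N$, not necessarily generic or closed. They are variants of the known maximum principle on such manifolds, cf.~\cite{HN2}.

\begin{lem}\label{second}
Let $q\in M$, and let $\psi$ be a smooth real function near $q$ with $d\psi|_{H_qM}=0$ and $\ell_\psi$ positive definite on $H_qM$. Then $Y^2\psi(q)>0$ for some local section $Y$ of $HM$.
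\end{lem}

{\bf Proof:} For the flat connection and any section $Y$ of $HM$ we have $\nabla_YY+\nabla_{JY}JY=J[JY,Y]$. Hence
\begin{equation}\label{sub}
Y^2\psi+(JY)^2\psi=\ell_\psi(Y)+d\psi(J[JY,Y]).
\end{equation}
Since $d\psi(q)$ vanishes on $T_qM\cap JT_qM$, there is a function $\rho$, zero on $M$, with $d\rho(q)=d\psi(q)$ on $JT_qM$. Subtracting (\ref{sub}) for $\rho$, whose left side is zero, we get
\[
Y^2\psi(q)+(JY)^2\psi(q)=\ell_\psi(Y(q))-\ell_\rho(Y(q)).
\]
Choose $Y(q)\ne0$ with $\ell_\rho(Y(q))\le0$. Then $Y$ or $JY$ has the required property. \qed

\begin{lem}\label{max}
Let $Q\Subset M$ be open, and let $F$ be smooth on an ambient neighborhood of $\overline Q$. Then
\[
\sup_Q|F|\le\sup_{\partial Q}|F|+A\sup_Q|\partial\overline\partial F|,
\]
where $A$ depends only on $N$ and an upper bound for $|z|$ on $Q$.
\end{lem}

{\bf Proof:} Let $|c|=1$ and $\psi=\Re(cF)+\lambda|z|^2$. If $\lambda$ exceeds a dimensional constant times $\sup_Q|\partial\overline\partial F|$, then $\ell_\psi>0$ at all points of $Q$. By Lemma \ref{second}, $\psi|_Q$ has no local maximum. So $\psi|_{\overline Q}$ attains its maximum on $\partial Q$, and the estimate follows. \qed

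\begin{lem}\label{unique}
Let $C\subset\C^N$ be compact and convex. A closed CR invariant subset $E$ of $M\setminus C$ which is relatively compact in $M$ is empty.
\end{lem}

{\bf Proof:} Suppose $q\in E$. Choose a closed ball, with center $a$, that contains $C$ but not $q$, and put $\psi=|z-a|^2$. The set $E\cap\{\psi\ge\psi(q)\}$ is compact, so $\psi|_E$ attains a maximum at some point $q'$. Short integral curves through $q'$ of sections $Y$ of $HM$ lie in $E$. Thus $Y\psi(q')=0$ and $Y^2\psi(q')\le0$ for all $Y$, contradicting Lemma \ref{second}. \qed

{\bf Graphs and slices.}
We return to generic $M$. By a \emph{graph} we mean a manifold
\begin{equation}\label{graph}
\{(\zeta,W(\zeta,s)):\zeta\in\C^m,\ s\in\R^d\},\qquad W=s+i\phi(\zeta,s),\qquad\|\phi_s\|\le\tfrac12,
\end{equation}
in $\C^{m+d}$, where $\phi$ is smooth with values in $\R^d$. We use $z=(\zeta,w)$ as ambient coordinates and $(\zeta,s)$ as coordinates on the graph, and write $\zeta=(\zeta_1,\zeta')$.

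Given $p\in M$, choose coordinates centered at $p$ with $T_pM=\{\Im w=0\}$. Here $\zeta_1$ may be any holomorphic function vanishing at $p$ with $d\zeta_1|_{H_pM}\ne0$. After cutting off the graphing function, $M$ coincides near $p$ with a graph satisfying $\|d\phi\|\le1/12$. We call such coordinates \emph{adapted}.

On a graph, the forms $dz_1,\dots,dz_{m+d},d\bar\zeta_1,\dots,d\bar\zeta_m$ are a coframe. The dual vector fields $D_1,\dots,D_{m+d},L_1,\dots,L_m$ commute, and $\db v=\sum L_jv\,d\bar\zeta_j$. A form $g=\sum g_j\,d\bar\zeta_j$ is \emph{closed} if $L_jg_k=L_kg_j$ for all $j,k$. If $F$ is smooth and holomorphic in $w$, then
\begin{equation}\label{restrict}
D_k(F|_M)=(\partial_{z_k}F)|_M,\qquad L_j(F|_M)=(\partial_{\bar\zeta_j}F)|_M.
\end{equation}

The \emph{slice} $M^c=M\cap\{\zeta_1=c\}$ is a graph of CR dimension $m-1$, defined in $\{\zeta_1=c\}$ by the same functions $\rho_k=\Im w_k-\phi_k$. Its Levi forms are therefore the restrictions of those of $M$ to the hyperplanes $HM\cap\ker d\zeta_1$. So \emph{the slices are weakly pseudoconcave wherever $M$ is weakly $2$-pseudoconcave}.

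We use two kinds of open sets $Q\Subset M$, each with a distinguished part $bQ$ of its boundary.
\begin{itemize}
\item[(I)] $M$ is weakly pseudoconcave on $Q$, and $bQ=\partial Q$.
\item[(II)] $Q=\Lambda\times Q'$ with $\Lambda\subset\C_{\zeta_1}$ and $Q'\subset\C^{m-1}\times\R^d$, $M$ is weakly $2$-pseudoconcave on $Q$, and $bQ=\overline\Lambda\times\partial Q'$.
\end{itemize}
Lemma \ref{max}, applied to $M$ or to each slice, gives in both cases
\begin{equation}\label{mp}
\sup_Q|F|\le\sup_{bQ}|F|+A\sup_Q|\partial\overline\partial F|.
\end{equation}

{\bf Admissible distributions.}
A distribution or form on $M$ is \emph{admissible} if its wave front set lies in the annihilator of $HM$. Differential operators with smooth coefficients preserve admissibility. By microlocal elliptic regularity \cite[Theorem 8.3.1]{H}, $v$ is admissible whenever $\db v$ is. In particular, CR distributions are admissible.

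Let $(\tau,\sigma)$ be dual to $(\zeta,s)$ on a graph. No nonzero covector with $\sigma=0$ annihilates $HM$. So if $v$ is admissible with compact support, $\hat v$ decreases rapidly in a cone $|\sigma|\le c|\tau|$. Hence, for some $\nu$ and all $k$,
\[
|\hat v(\tau,\sigma)|\le C_k(1+|\tau|)^{-k}(1+|\sigma|)^{k+\nu}.
\]
Thus, locally and for every $k$, an admissible distribution is a $\mathcal C^k$ function of $\zeta$ with values in some Sobolev space $H^{-l}(\R^d_s)$.

{\bf Gaussians.}
Put $[w]^2=\sum w_k^2$ and $k_\epsilon(w)=(4\pi\epsilon)^{-d/2}e^{-[w]^2/4\epsilon}$ for $0<\epsilon\le1$. Let $v$ be admissible on a graph, with support bounded in the $s$-direction. Define
\[
G_\epsilon v(\zeta,w)=\int_{\R^d}k_\epsilon\bigl(w-W(\zeta,s')\bigr)\,v(\zeta,s')\det W_s(\zeta,s')\,ds'.
\]
This function is smooth, and entire in $w$. It has the following standard properties, cf.~\cite{BT} and \cite[\S II.1]{BCH}.
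\begin{itemize}
\item[(G1)] $\partial_{\bar\zeta_j}G_\epsilon=G_\epsilon L_j$, \ $\partial_{z_k}G_\epsilon=G_\epsilon D_k$, \ and $\partial_\epsilon G_\epsilon=\Delta_wG_\epsilon$, where $\Delta_w=\sum\partial_{w_k}^2$.
\item[(G2)] On each compact subset of $M$ we have $|G_\epsilon v|\le C\epsilon^{-\nu}$ for some $C,\nu$.
\item[(G3)] As $\epsilon\downarrow0$, $G_\epsilon v|_M\to v$ in the sense of distributions. The convergence is locally uniform on each open set where $v$ is continuous.
\end{itemize}
We recall the reasons. Property (G1) comes from integrating $d(v\,dW_1\wedge\dots\wedge dW_d)$ over the fibers $\zeta=\mathrm{const}$, and from
\begin{equation}\label{parts}
\int (D_{m+k}v)\det W_s\,ds=0,\qquad k=1,\dots,d.
\end{equation}
The inequality $\Re[W(\zeta,s)-W(\zeta,s')]^2\ge\frac34|s-s'|^2$ gives (G2), and shows that $G_\epsilon v|_M$ is exponentially small off $\supp v$. For continuous $v$, (G3) follows by substituting $s'=s+\sqrt\epsilon\,y$. The general case follows by cutting off and by duality, the kernel being symmetric.

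\section{Solutions of polynomial growth}

In this section $M$ is a graph (\ref{graph}) with $m\ge2$. The next proposition underlies all our extension results.

\begin{prop}\label{core}
Let $\Lambda\subset\C$ be an open disc, $a>0$, $0<b_0<b$, and $Q'=\{|\zeta'|<a,\ |s|<b\}$. Assume that
\begin{equation}\label{osc}
|\phi(\zeta,s)-\phi(\tilde\zeta,s)|\le\tfrac14(b-b_0)\quad\text{for }\zeta,\tilde\zeta\in\Lambda\times\{|\zeta'|\le a\},\ |s|\le b_0.
\end{equation}
Let $g$ be a closed admissible $(0,1)$-form on $\Lambda\times\C^{m-1}\times\R^d$. Assume that $g$ is supported in $\{|\zeta'|\le a,\ |s|\le b_0\}$ and vanishes for $\zeta_1$ in a nonempty open set $\Lambda_0\subset\Lambda$. Suppose that either
\begin{itemize}
\item[\rm(I)] $\supp g$ is compact and $M$ is weakly pseudoconcave on $\Lambda\times Q'$, or
\item[\rm(II)] $M$ is weakly $2$-pseudoconcave on $\Lambda\times Q'$.
\end{itemize}
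Then $g=\db f$ for a distribution $f$ supported in $\Lambda\times\overline{Q'}$. In case {\rm(I)}, $\supp f$ is compact.
\end{prop}

We shall construct $f$ as a boundary value, by means of the following lemma.

\begin{lem}\label{bv}
Let $F_\epsilon(\zeta,w)$ be smooth in $(\epsilon,\zeta,w)$, entire in $w$, and satisfy $\partial_\epsilon F_\epsilon=\Delta_wF_\epsilon$. Suppose that $|F_\epsilon|\le C\epsilon^{-\nu}$ on an open set $Q\subset M$. Then $F_\epsilon|_Q$ converges in $\mathcal D'(Q)$ as $\epsilon\downarrow0$.
\end{lem}

{\bf Proof:} Let $\mu$ be $\det W_s$ times Lebesgue measure, and let $\Delta=\sum_kD_{m+k}^2$. For $\varphi\in\mathcal C^\infty_c(Q)$ put $I(\epsilon)=\int F_\epsilon\varphi\,d\mu$. By (\ref{restrict}) and (\ref{parts}),
\[
I^{(k)}(\epsilon)=\int F_\epsilon\,\Delta^k\varphi\,d\mu=O(\epsilon^{-\nu})\qquad\text{for every }k.
\]
Take $k\ge\nu+2$. Taylor's formula at $\epsilon=1$ shows that $I'$ is bounded, so $I$ has a limit at $0$. The limit is a distribution by the Banach--Steinhaus theorem. \qed

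{\bf Proof of Proposition \ref{core}:}
\emph{The ambient equation.} Put $\gamma_j=G_\epsilon g_j$. These functions vanish for $|\zeta'|>a$ and for $\zeta_1\in\Lambda_0$. By (G1), $\partial_{\bar\zeta_j}\gamma_k=\partial_{\bar\zeta_k}\gamma_j$. Define, for $\zeta_1\in\Lambda$,
\[
F_\epsilon(\zeta,w)=\frac1\pi\int_\C\frac{\gamma_m(\zeta_1,\dots,\zeta_{m-1},t,w)}{\zeta_m-t}\,dA(t).
\]
Since $m\ge2$, every $\gamma_j$ has compact support in $\zeta_m$. Therefore
\begin{equation}\label{dbar}
\overline\partial F_\epsilon=\sum\gamma_j\,d\bar\zeta_j,\qquad\partial_\epsilon F_\epsilon=\Delta_wF_\epsilon.
\end{equation}
For fixed $w$, the function $F_\epsilon$ is holomorphic on the connected set $\Lambda\times\{|\zeta'|>a\}$, and it is zero for $\zeta_1\in\Lambda_0$. Hence $F_\epsilon=0$ for $|\zeta'|\ge a$. In case (I) it is also zero for $\zeta_1$ outside a compact subset of $\Lambda$ that is independent of $\epsilon$.

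\emph{Decay for $|s|\ge b$.} Let $\zeta,\tilde\zeta\in\Lambda\times\{|\zeta'|\le a\}$, $|s|\ge b$ and $|s'|\le b_0$. By (\ref{graph}) and (\ref{osc}),
\[
|\phi(\zeta,s)-\phi(\tilde\zeta,s')|\le\tfrac12|s-s'|+\tfrac14(b-b_0)\le\tfrac34|s-s'|.
\]
It follows that
\[
\Re[W(\zeta,s)-W(\tilde\zeta,s')]^2\ge\tfrac7{16}(b-b_0)^2.
\]
So the kernel defining $\gamma_m(\tilde\zeta,W(\zeta,s))$ is exponentially small near $\supp g_m$, together with its derivatives in $s'$. Integrating in $\tilde\zeta_m$, we see that $F_\epsilon|_M\to0$ uniformly on compact subsets of $\{\zeta_1\in\Lambda,\ |s|\ge b\}$.

\emph{Polynomial growth.} Let $\Lambda_1\Subset\Lambda$ be a disc and $Q=\Lambda_1\times Q'$. In case (I) take $\Lambda_1$ so large that $F_\epsilon=0$ over $\partial\Lambda_1$. By the preceding steps, $F_\epsilon$ is uniformly bounded on $bQ$. By (\ref{dbar}) and (G1), the coefficients of $\partial\overline\partial F_\epsilon$ are the functions $G_\epsilon(D_kg_j)$. By (G2) they are $O(\epsilon^{-\nu})$ on $Q$. Now (\ref{mp}) gives
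\[
\sup_Q|F_\epsilon|\le C\epsilon^{-\nu}.
\]

\emph{The boundary value.} We have obtained a polynomial bound near every point of $M\cap\{\zeta_1\in\Lambda\}$. By Lemma \ref{bv}, $F_\epsilon|_M$ converges to a distribution $f$, whose support is as claimed by the first two steps. Finally (\ref{restrict}), (\ref{dbar}) and (G3) give $L_jf=\lim G_\epsilon g_j|_M=g_j$. \qed

The same inequality (\ref{mp}) controls regularity.

\begin{lem}\label{reg}
Let $Q$ be of type {\rm(I)} or {\rm(II)}, and let $v$ be a distribution near $\overline Q$ with $\db v$ smooth. If $v$ is continuous, or smooth, near $bQ$, then it is so on $Q$. If $v$ is CR and is a holomorphic germ near $bQ$, then it is a holomorphic germ on $Q$.
\end{lem}

{\bf Proof:} Choose a cutoff function $\theta$ equal to $1$ near $\overline Q$, and put $V_\epsilon=G_\epsilon(\theta v)$. The coefficients $G_\epsilon(D_kL_j(\theta v))$ of $\partial\overline\partial V_\epsilon$ converge uniformly on $\overline Q$ by (G3). If $v$ is continuous near $bQ$, then $V_\epsilon$ converges uniformly on $bQ$. Applying (\ref{mp}) to $V_\epsilon-V_{\epsilon'}$ gives uniform convergence on $Q$, so $v$ is continuous there. For smoothness, apply this to all derivatives of $v$ with respect to the commuting frame $D_k,L_j$.

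In the last case, $v$ is smooth by what we just proved. Every $D^\alpha v$ is CR, so (\ref{mp}) and Cauchy's inequalities give in the limit
\[
\sup_Q|D^\alpha v|\le\sup_{bQ}|D^\alpha v|\le C^{|\alpha|+1}\alpha!\,.
\]
Thus the series $T_q(z)=\sum_\alpha D^\alpha v(q)(z-q)^\alpha/\alpha!$, $q\in Q$, converge on polydiscs of a fixed radius. Since $d(D^\alpha v)=\sum_kD_kD^\alpha v\,dz_k$ on $M$, the differential of $T_q(z)$ in $q$ telescopes to zero. Hence $T_q$ is locally independent of $q$, and it extends $v$ because $T_q(q)=v(q)$. \qed

\section{Extension near a point and on graphs}

The positive statements of Theorem \ref{main} are contained in the following result.

\begin{thm}\label{general}
Let $m\ge2$, and let $U$ be one of the following.
\begin{itemize}
\item[\rm(A)] $U=M\cap\{|z|<\delta\}$ with $\delta$ small, in adapted coordinates at a point near which $M$ is weakly pseudoconcave.
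\item[\rm(B)] $U=M$ is a weakly pseudoconcave graph {\rm(\ref{graph})}.
\item[\rm(C)] $U=M$ is weakly $2$-pseudoconcave and closed in a Stein manifold.
\end{itemize}
Then the following hold.

{\bf a)} Every closed admissible $(0,1)$-form $g$ with compact support in $U$ equals $\db f$ for a distribution $f$ with compact support in $U$.

{\bf b)} Let $V\subset U$ be open, $K\subset V$ compact, and $v\in\mathcal D'(V)$ with $\db v$ smooth. If $v$ is continuous, or smooth, on $V\setminus K$, then it is so on $V$. If $v$ is CR and is a holomorphic germ on $V\setminus K$, then it is a holomorphic germ on $V$.

{\bf c)} Hartogs extension holds in $U$ for all four classes.
\end{thm}

Case (B) includes every weakly pseudoconcave rigid graph $\Im w=\phi(\zeta)$. For holomorphic germs on hypersurface graphs, \cite{P} gives extension without any bound on $\phi_s$. Parts a) and b) in case (C) will be proved in Section 6.

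{\bf Proof of a) and b) in cases (A) and (B):}
Part b) is Lemma \ref{reg} for a set of type (I) with $K\subset Q\Subset V$.

For a) in case (B), choose $\Lambda,a,b_0$ so large that $\supp g$ lies in $\Lambda\times\{|\zeta'|\le a,\ |s|\le b_0\}$. Then choose $b$ so large that (\ref{osc}) holds, and apply Proposition \ref{core}.

In case (A) take $\Lambda=\{|\zeta_1|<\delta\}$, $a=b_0=\delta$ and $b=2\delta$. The set $\Lambda\times\{|\zeta'|\le a\}$ has diameter less than $3\delta$ and $\|d\phi\|\le1/12$, so (\ref{osc}) holds. For small $\delta$, the closure of $\Lambda\times Q'$ lies in an open set where $M$ agrees with the graph and is weakly pseudoconcave. Proposition \ref{core} gives a solution $f$ with compact support in that set. Choose a closed ball $C=\{|z|\le\delta'\}\supset\supp g$ with $\delta'<\delta$. The set $\supp f\setminus C$ is CR invariant, hence empty by Lemma \ref{unique}. \qed

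{\bf Proof that a) and b) imply c):}
Let $K$ be non-confining and let $u$ be a CR distribution on $V\setminus K$. Choose $\theta\in\mathcal C_c^\infty(V)$ equal to $1$ near $K$. The form
\[
g=\db((1-\theta)u)=-u\,\db\theta
\]
is closed, admissible and compactly supported in $V$. Take $f$ as in a). Then $\tilde u=(1-\theta)u-f$ is CR on $V$.

The distribution $\theta u+f$ is CR on $U\setminus K$. Its support is CR invariant and relatively compact in $U$, so it is empty. Thus $\tilde u=u$ on $V\setminus K$. By b), $\tilde u$ belongs to the same class as $u$. \qed

{\bf Proof of Corollary \ref{bochner}:}
Extend $\db u$ by zero to a smooth closed form $g$ on $U$. The solution $f$ given by a) is smooth by b). It is CR on $U\setminus\overline\Omega$, and vanishes there because $\overline\Omega$ is non-confining. Hence $u-f$ is the required function. \qed

\section{Obstructions to local extension}

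We now prove necessity in Theorem \ref{main} a). Let $U$ be a neighborhood of $p$ which is relatively compact in an adapted chart.

Every compact set $K\subset U$ on which $\zeta$ has a constant value $\zeta^0$ is non-confining. Indeed, let $q\in U\setminus K$, and take a ray in $\C^m$ which starts at $\zeta(q)$ and afterwards avoids $\zeta^0$. Since $d\zeta$ is an isomorphism on $HM$, the ray lifts to a curve through $q$ tangent to $HM$. The maximal lift in $U$ avoids $K$ and leaves every compact subset of $U$.

{\bf Case 1: some Levi form $\ell_\rho$ at a point $q\in U$ is positive definite.}
For large $\lambda$, the function $\rho+\lambda\sum\rho_k^2$ is strictly plurisubharmonic near $q$ and zero on $M$. Its Taylor expansion gives a holomorphic polynomial $h$ with
\begin{equation}\label{peak}
h(q)=0,\qquad dh|_{H_qM}=0,\qquad\Re h\le-c|z-q|^2
\end{equation}
on a neighborhood $V$ of $q$ in $U$, where $c>0$. Using the principal square root, set $u=\exp((-h)^{-1/2})$ on $V\setminus\{q\}$. This is a holomorphic germ. We have $\Re(-h)^{-1/2}\ge c'|z-q|^{-1/2}$ and $|h|\ge c|z-q|^2$. So all derivatives of $1/u$ vanish to infinite order at $q$.

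Let $\varphi_r$ be bump functions of integral $1$, supported in $\{r<|z-q|<2r\}$, whose derivatives grow polynomially in $1/r$. Then $\varphi_r/u\to0$ in $\mathcal C_c^\infty(V)$ as $r\to0$, while $\langle u,\varphi_r/u\rangle=1$. Hence $u$ does not extend across $K=\{q\}$, even as a distribution.

{\bf Case 2: $M$ is weakly pseudoconcave on $U$ and $m=1$.}
All Levi forms vanish, since $\rho$ may be replaced by $-\rho$. Thus $HM$ is integrable. Near $p$ there are coordinates $(\zeta,t)\in\C\times\R^d$ with $t$ constant on the leaves, and in them the CR equation reads $\partial u/\partial\bar\zeta=0$. Let $\chi(t)\ge0$ be a nonzero bump function with small support near $t(p)$. The function $u=\chi(t)/\zeta$ is smooth and CR off $K=\{0\}\times\supp\chi$. A CR extension, integrated in $t$ against $\chi$, would give a holomorphic extension of $1/\zeta$ to $0$.

{\bf Conclusion of the proof of Theorem \ref{main} a):}
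Sufficiency is case (A) of Theorem \ref{general}. If the condition fails, every small $U$ falls under Case 1 or Case 2. In both cases we found a smooth CR function with no extension as a CR distribution. So Hartogs extension fails for each of the first three classes. \qed

\section{Generalisation to closed submanifolds of Stein manifolds}

We shall shrink the set on which the equation is still unsolved, in the spirit of Andreotti and Grauert \cite{AG}. Proposition \ref{core} requires smooth slices, so this set must be touched at a noncharacteristic point. The first lemma, which is related to Bony's argument \cite{Bo}, provides such a point. We write $x\cdot y$ for the real scalar product on $\C^N$.

\begin{lem}\label{touch}
Let $M\subset\C^N$ be a weakly pseudoconcave CR submanifold, and let $Z\subset M$ be compact and nonempty. There are $p\in Z$ and a complex affine function $\zeta_1$ such that $\zeta_1(p)=0$, $d\zeta_1|_{H_pM}\ne0$, and
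\begin{equation}\label{cap}
\Re\zeta_1\le-|z-p|^2
\end{equation}
on the convex hull of $Z$.
\end{lem}

{\bf Proof:} It suffices to find $a\in\C^N$ and a point $p\in Z$ farthest from $a$, such that the differential of $|z-a|^2$ is nonzero on $H_pM$. We then take $\zeta_1=2\sum(z_k-p_k)\overline{(p_k-a_k)}$. Indeed, (\ref{cap}) describes the closed ball with center $a$ through $p$, and this ball contains $Z$.

Let $p_0\in Z$ have maximal norm, and put $\psi=|z+p_0|^2$. For $z\in Z$ we have
\begin{equation}\label{margin}
\psi(z)+|z-p_0|^2=2|z|^2+2|p_0|^2\le\psi(p_0).
\end{equation}
If $d\psi\ne0$ on $H_{p_0}M$, we are done. Otherwise Lemma \ref{second} gives a section $Y$ of $HM$ with $Y^2\psi(p_0)>0$. Extend $Y$ to an ambient vector field, and let $e$ be the gradient of $Y\psi$ at $p_0$. Then $e\cdot Y(p_0)=Y^2\psi(p_0)$.

For $t>0$, the function $\psi_t=\psi+t\,e\cdot z$ differs by a constant from the squared distance to a point. Let $p_t$ maximize it on $Z$. From $\psi_t(p_t)\ge\psi_t(p_0)$ and (\ref{margin}) we get
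\[
t\,e\cdot(p_t-p_0)\ge|p_t-p_0|^2.
\]
Hence $|p_t-p_0|\le t|e|$ and $e\cdot(p_t-p_0)\ge0$. Since $Y\psi(p_0)=0$, it follows that
\[
Y\psi_t(p_t)=e\cdot(p_t-p_0)+t\,Y^2\psi(p_0)+O(t^2)>0
\]
for small $t$. So $p=p_t$ has the required property. \qed

\begin{lem}\label{step}
Let $X$ be a complex submanifold of an open set in $\C^N$, and let $M\subset X$ be generic and weakly $2$-pseudoconcave. Let $p\in M$, and let $\zeta_1$ be complex affine with $\zeta_1(p)=0$ and $d\zeta_1|_{H_pM}\ne0$. Let $C$ be a compact convex set on which {\rm(\ref{cap})} holds, and let $V$ be a neighborhood of $p$ in $M$.

{\bf a)} Let $g$ be a closed admissible $(0,1)$-form on $V$, and let $f$ solve $\db f=g$ on $V\setminus C$. Then $f$ extends to a solution on $(V\setminus C)\cup V'$, for some neighborhood $V'$ of $p$.

{\bf b)} Let $v\in\mathcal D'(V)$ with $\db v$ smooth. If $v$ has one of the regularity properties of Lemma \ref{reg} on $V\setminus C$, then it has that property near $p$. (For holomorphic germs we assume that $v$ is CR.)
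\end{lem}

{\bf Proof:} Complete $\zeta_1$ to adapted coordinates on $X$ at $p$. Fix $\delta$ so small that the box $\{|\zeta_1|\le\delta,\ |\zeta'|\le2\delta,\ |s|\le3\delta\}$ lies in $V$ and in the region where $M$ agrees with the graph. By (\ref{cap}) there is $\eta\in(0,\delta)$ such that all points of $M\cap C$ with $|\zeta_1|\le\eta$ lie in this box and satisfy $|\zeta'|,|s|<\delta/2$. Set
\begin{gather*}
\Lambda=\{|\zeta_1|<\eta\},\qquad Q'=\{|\zeta'|<\delta,\ |s|<2\delta\},\\
V'=\Lambda\times\{|\zeta'|<2\delta,\ |s|<3\delta\}.
\end{gather*}
Then $\overline\Lambda\times\partial Q'$ is disjoint from $C$, and b) follows from Lemma \ref{reg} for type (II).

For a), note that $\Re\zeta_1\le0$ on $C$. So we can choose a smooth function $\theta$ on $V'$ which equals $1$ near $C\cap V'$, is supported in $\{|\zeta'|,|s|\le\delta\}$, and vanishes for $\Re\zeta_1>\eta/2$. The form
\[
g'=g-\db((1-\theta)f)=\theta g+f\,\db\theta
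\]
is closed, admissible and supported in $\supp\theta$. Case (II) of Proposition \ref{core} applies with $a=b_0=\delta$ and $b=2\delta$; condition (\ref{osc}) is checked as in Section 4. We obtain $f'$ with $\db f'=g'$ and $\supp f'\subset\Lambda\times\overline{Q'}$. Then $\tilde f=(1-\theta)f+f'$ solves $\db\tilde f=g$ on $V'$.

It remains to compare $\tilde f$ with $f$. Their difference $f'-\theta f$ is CR on $V'\setminus C$, and its support $E$ is contained in $\Lambda\times\overline{Q'}$. Fix $c\in\Lambda$. Curves tangent to $HM^c$ are tangent to $HM$, so $E\cap M^c$ is a closed CR invariant subset of $(M^c\cap V')\setminus C$. It is relatively compact in the weakly pseudoconcave manifold $M^c\cap V'$. By Lemma \ref{unique} it is empty. Hence $\tilde f=f$ on $V'\setminus C$. \qed

{\bf Conclusion of the proof of Theorem \ref{general} and Theorem \ref{main} b):}
Embed $X$ properly in $\C^N$. Then $M$ is a closed weakly $2$-pseudoconcave CR submanifold of $\C^N$.

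To prove part a) of Theorem \ref{general}, consider the family $\mathcal K$ of compact convex sets $C\subset\C^N$, possibly empty, such that $\db f=g$ has a solution $f_C$ on $M\setminus C$ with bounded support. A ball containing $\supp g$ belongs to $\mathcal K$, with $f_C=0$. The solution $f_C$ is unique, by Lemma \ref{unique} applied to the support of a difference. Therefore the solutions belonging to a chain in $\mathcal K$ agree on their common domains, and the intersection of the chain belongs to $\mathcal K$. By Zorn's lemma, $\mathcal K$ has a minimal element $C$.

Suppose that $Z=M\cap C$ is nonempty. The convex hull of $Z$ lies in $C$ and has the same intersection with $M$, so it equals $C$ by minimality. Choose $p$ and $\zeta_1$ by Lemma \ref{touch}. By Lemma \ref{step} a), $f_C$ extends to a solution on $(M\setminus C)\cup V'$, where $V'$ is a neighborhood of $p$. By (\ref{cap}), we have $Z\cap\{\Re\zeta_1>-\kappa\}\subset V'$ for small $\kappa>0$. Thus $C\cap\{\Re\zeta_1\le-\kappa\}$ belongs to $\mathcal K$. It does not contain $p$, which contradicts minimality. So $M\cap C=\emptyset$, and $f_C$ is the desired solution.

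To prove part b), let $Z\subset K$ be the compact set of points near which $v$ lacks the regularity in question. If $Z\ne\emptyset$, apply Lemma \ref{touch} to $Z$, and then Lemma \ref{step} b) with $C$ the convex hull of $Z$. This shows that $v$ is regular near a point of $Z$, a contradiction.

Part c) follows as in Section 4, and it contains Theorem \ref{main} b). \qed

\section{One-sided extension and the role of $2$-pseudoconcavity}

{\bf Proof of Theorem \ref{levi}:}
Let $M$ be weakly $2$-pseudoconcave. Since $d\psi(p)\ne0$, a quadratic change of coordinates centered at $p$ gives
\[
\psi=\Re z_1+P(z)+o(|z|^2),
\]
with $P$ a positive definite Hermitian form. The intersection $C$ of $\{\psi\le0\}$ with a small closed ball about $p$ is convex. A large positive multiple $\zeta_1$ of $z_1$ satisfies (\ref{cap}) on $C$, and $d\zeta_1|_{H_pM}\ne0$. Lemma \ref{step} a) with $g=0$ gives the extension.

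Conversely, suppose that some Levi form $\ell_\rho$ at $p$ has at most one nonpositive eigenvalue. Choose adapted coordinates such that $\ell_\rho$ is positive definite on $H_pM\cap\ker d\zeta_1$. For large $\lambda$, the function $\rho+\lambda\sum\rho_k^2+\lambda|\zeta_1|^2$ is strictly plurisubharmonic near $p$ and zero on the slice $M^0$. As in (\ref{peak}), we obtain a holomorphic polynomial $h$ with $h(p)=0$, $dh|_{H_pM}=0$ and $\Re h\le-c|z|^2$ on $M^0$ near $p$. Put
\[
\psi=\Re(\zeta_1+h)+\tfrac c2|z|^2.
\]
This function satisfies the hypotheses of the theorem and is nonpositive on $M^0$ near $p$. So $1/\zeta_1$ is a CR function on $\{\psi>0\}$ near $p$.

Suppose that $\tilde u$ extends it across $p$. Then $\zeta_1\tilde u-1$ is CR and vanishes on $\{\psi>0\}$. Every point near $p$ is joined to this set by a short curve tangent to $HM$, because $d\psi|_{H_pM}\ne0$. Hence $\zeta_1\tilde u=1$ near $p$. This is impossible, since the admissible distribution $\tilde u$ has a trace on $\{\zeta_1=0\}$. \qed

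Thus compact singularities are excluded locally by weak pseudoconcavity when $m\geq2$, while one-sided extension requires a second nonpositive eigenvalue. The following example, of the type found in \cite{HN1}, shows that the global theorem can fail without it.

\begin{expl}\label{quadric}\rm
For $m\ge2$ let
\[
M=\{|z_1|^2+\dots+|z_m|^2-|z_{m+1}|^2=1\}\subset\C^{m+1}.
\]
Its Levi form has signature $(m-1,1)$, so Hartogs extension holds near every point by Theorem \ref{main} a). The set $K=M\cap\{z_{m+1}=0\}$ is compact. Its complement is connected and Levi nondegenerate, hence a single unbounded CR orbit, so $K$ is non-confining. Yet $1/z_{m+1}$ has no continuous extension across $K$. \qed
\end{expl}

On the other hand, the quadric $\Im w=|\zeta_1|^2-|\zeta_2|^2$ is not weakly $2$-pseudoconcave and has global Hartogs extension, by case (B) of Theorem \ref{general}. We do not know a geometric criterion that decides the global problem for all closed weakly pseudoconcave manifolds.

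\begin{thebibliography}{BCH}

\bibitem[AG]{AG} A.~Andreotti, H.~Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962), 193--259.

\bibitem[BT]{BT} M.~S.~Baouendi, F.~Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. 113 (1981), 387--421.

\bibitem[BCH]{BCH} S.~Berhanu, P.~D.~Cordaro, J.~Hounie, \emph{An Introduction to Involutive Structures}, Cambridge University Press, 2008.

\bibitem[BDP]{BDP} A.~Boggess, R.~Dwilewicz, E.~Porten, \emph{On the Hartogs extension theorem for unbounded domains in $\C^n$}, arXiv preprint, 2017.

\bibitem[Bo]{Bo} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969), 277--304.

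\bibitem[Br]{Br} J.~Brinkschulte, \emph{The Hartogs phenomenon in hypersurfaces with constant signature}, Ann. Mat. Pura Appl. 183 (2004).

\bibitem[E]{E} L.~Ehrenpreis, \emph{A new proof and an extension of Hartogs' theorem}, Bull. Amer. Math. Soc. 67 (1961), 507--509.

\bibitem[He]{He} G.~M.~Henkin, \emph{The Hartogs--Bochner effect on CR manifolds}, Soviet Math. Dokl. 29 (1984), 78--82.

\bibitem[HM]{HM} G.~Henkin, V.~Michel, \emph{Principe de Hartogs dans les vari\'et\'es CR}, J. Math. Pures Appl. 81 (2002), 1313--1395.

\bibitem[HN1]{HN1} C.~D.~Hill, M.~Nacinovich, \emph{Aneurysms of pseudoconcave CR manifolds}, Math. Z. 220 (1995), 347--367.

\bibitem[HN2]{HN2} C.~D.~Hill, M.~Nacinovich, \emph{Weak pseudoconcavity and the maximum modulus principle}, Ann. Mat. Pura Appl. 182 (2003), 103--112.

\bibitem[HP]{HP} C.~D.~Hill, E.~Porten, \emph{The H-principle and pseudoconcave CR manifolds}, arXiv:0710.5728.

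\bibitem[H]{H} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[LT]{LT} C.~Laurent-Thi\'ebaut, \emph{R\'esolution du $\overline\partial_b$ \`a support compact et ph\'enom\`ene de Hartogs--Bochner dans les vari\'et\'es CR}, Proc. Sympos. Pure Math. 52, Part 3 (1991), 239--249.

\bibitem[P]{P} E.~Porten, \emph{The Hartogs phenomenon on weakly pseudoconcave hypersurfaces}, Math. Ann. 354 (2012), 659--683.

\bibitem[T]{T} F.~Treves, \emph{Hypo-Analytic Structures: Local Theory}, Princeton University Press, 1992.

\end{thebibliography}

\end{document}
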